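\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[parfill]{parskip}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\gS}{g_{\mathrm{S}}}
\newcommand{\gF}{g_{\mathrm{F}}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Unbounded Betti numbers of non-collapsed five-manifolds with bounded Ricci curvature}
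\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct closed simply connected five-manifolds with bounded Ricci curvature, bounded diameter, volume bounded below, and arbitrarily large second Betti number. By a theorem of Cheeger--Naber, this cannot happen in dimension four. The topology is carried by a new complete Ricci-flat orbifold, in which a Schwarzschild metric is glued into a line of Eguchi--Hanson spaces.
\end{abstract}

\section{Introduction}

We are concerned with the class $\mathcal{M}(n,v_0,D)$ of closed Riemannian $n$-manifolds satisfying
\[
|\Ric| \leq n-1, \qquad \Vol \geq v_0>0, \qquad \diam \leq D.
\]
The general aim is to decide how much topology these conditions allow. In this work we consider the Betti numbers.

Gromov \cite{Gro81} bounded the Betti numbers in terms of the diameter and a lower bound on sectional curvature. A lower bound on Ricci curvature does not suffice, as shown by Sha--Yang \cite{SY91}, and Perelman \cite{Per97} found examples on four-manifolds which are also non-collapsed. Two-sided Ricci bounds are much more restrictive. Anderson--Cheeger \cite{AC91} proved that $\mathcal{M}(n,v_0,D)$ contains finitely many diffeomorphism types once $\int|\Rm|^{n/2}$ is bounded, and Cheeger--Naber \cite{CN15} removed this hypothesis when $n=4$. In every dimension, limits of manifolds in $\mathcal{M}(n,v_0,D)$ are smooth outside a set of codimension four \cite{CN15}, and Jiang--Naber \cite{JN21} bounded both the measure of this set and $\int|\Rm|^2$. For open problems in this area we refer to \cite{Nab20}.

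The basic way to create topology near a singular set of codimension four is to resolve it by a family of Ricci-flat ALE spaces, and this adds two-dimensional cycles. Since the singular set has bounded measure, it is natural to ask whether $b_2$ is bounded on $\mathcal{M}(n,v_0,D)$. The first case not covered by \cite{CN15} is $n=5$. There $b_1$ is bounded and $b_3=b_2$, so the question is whether the rational homology is bounded at all.

We show that it is not. A single singular line can hold any number of additional surgeries, each confined to a region of very small diameter. The local picture is
\[
\R\times\CC^2/\Z_{2k} \ \longleftarrow\ \R\times E/\Z_k \ \rightsquigarrow\ Y_k .
\]
Here $E$ is the Eguchi--Hanson space and $\Z_k$ lies in a triholomorphic circle action. The first arrow contracts the zero section of $E$. For large $k$, the equator of the zero section is a short closed geodesic in $E/\Z_k$. The second arrow is a surgery on one copy of this geodesic, modeled on the five-dimensional Schwarzschild metric.

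Surgery by Schwarzschild metrics on short circles was used by Anderson \cite{And92} to produce almost Ricci-flat manifolds. Those examples collapse. Ours do not, because we fix $k$ once and for all. The price is that the gluing error can no longer be sent to zero, and the Einstein equation has to be solved exactly on $Y_k$.

\begin{rmk}
Gluing Eguchi--Hanson metrics into an Einstein orbifold is obstructed; see Biquard \cite{Biq13} and Brendle--Kapouleas \cite{BK17}. When the metrics are glued along a submanifold, the obstruction becomes a differential equation for their size, as in the work of Joyce--Karigiannis \cite{JK21} on $G_2$-manifolds. In our setting it is an ordinary differential equation, with a source term coming from the Schwarzschild metric.
\end{rmk}

\begin{rmk}
Complete Ricci-flat metrics which do not split, although their tangent cone at infinity does, were constructed on $\CC^n$, $n\geq3$, by Y. Li \cite{Li19}, Conlon--Rochon \cite{CR21} and Sz\'ekelyhidi \cite{Sze19}. Like $Y_k$, they are modeled at infinity on growing families of Ricci-flat fibers, and our weights are similar to theirs. These constructions use the complex Monge--Amp\`ere equation, which is not available in dimension five.
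\end{rmk}

We prove:

\begin{thm}\label{thm-main}
There are constants $v_0,D>0$ and closed simply connected Riemannian five-manifolds $(M_j,g_j)$ such that
\[
|\Ric(g_j)|\leq 4,\qquad \Vol(M_j,g_j)\geq v_0,\qquad \diam(M_j,g_j)\leq D,\qquad b_2(M_j)\geq j .
\]
\end{thm}

After taking products with tori, it follows that $b_2$ is bounded on all the classes $\mathcal{M}(n,v_0,D)$ of a given dimension if and only if $n\leq4$. The metrics $g_j$ are not Einstein, and we do not address the corresponding question for Einstein metrics.

The proof starts with the local model. We let the size of $E$ vary along $\R$, and use this freedom to remove the obstruction to solving $\Ric=0$ on $Y_k$. The size turns out to have a minimum at the surgery and to grow at both ends. We then stop this growth at a large distance, with an error in the Ricci tensor that is arbitrarily small at the scale of that distance. The resulting blocks can be placed end to end, in any number, along the singular circle of $S^5/\Z_{2k}$.

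\section{Preliminaries}\label{sect-prelims}

\subsection{The Linearized Ricci Operator}

For a metric $g$, let $L_g$ be one half of the Lichnerowicz Laplacian, and let $B_gh=\dv h-\frac12 d\operatorname{tr}h$. Then
\[
D\Ric_g(h)=L_gh+\tfrac12\mathcal{L}_{B_gh}\,g .
\]
If $g$ is Ricci-flat, then $2L_g=\nabla^*\nabla-2\mathring{R}$ and $2B_gL_g=\nabla^*\nabla B_g$. On functions we write $\Delta=-\nabla^*\nabla$. We fix a smooth cutoff $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

\subsection{Eguchi--Hanson Metrics}

\subsubsection{The Four-Dimensional Model}

Let $E=T^*S^2$ be the minimal resolution of $\CC^2/\Z_2$. Write the flat metric as $ds^2+s^2(\sigma_1^2+\sigma_2^2+\sigma_3^2)$, with $SU(2)$-invariant forms $\sigma_i$. For $\zeta>0$, the Eguchi--Hanson metric \cite{EH78} is the hyperk\"ahler metric
\[
g_\zeta=\frac{s^2}{r^2}(ds^2+s^2\sigma_1^2)+r^2(\sigma_2^2+\sigma_3^2),\qquad r=(s^4+\zeta^2)^{1/4}.
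\]
It is isometric to $\zeta g_1$ by a dilation in $s$, and its volume form does not depend on $\zeta$. Let $A$ be the symmetric tensor with eigenvalues $(-1,-1,1,1)$ in the frame $(ds,\sigma_1,\sigma_2,\sigma_3)$. The variation
\[
e=\partial_\zeta g_\zeta=\zeta r^{-4}A
\]
is trace-free and divergence-free, and it satisfies $L_{g_\zeta}e=0$ and $\int_E|e|^2=\pi^2$.

Let $K$ generate a circle in the isometry group $SU(2)/\Z_2$, with period $2\pi$. This circle acts freely away from the two poles of the zero section, where it has weights $(1,-1)$. Together with the rotations of the fibers of $T^*S^2$, it generates a torus $T^2$. We will use the following standard facts (see \cite{Biq13}).

\begin{enumerate}[label=(EH \Roman*),align=left]
\item\label{EH1} \textit{Stability:} The operator $L_{g_\zeta}$ is non-negative.
\item\label{EH2} \textit{Kernel:} A $T^2$-invariant solution of $L_{g_\zeta}h=0$ which tends to zero at infinity is a multiple of $e$.
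\end{enumerate}

Both hold because trace-free symmetric tensors are triples of anti-self-dual forms, on which $2L_{g_\zeta}$ acts as the Hodge Laplacian. The decaying harmonic anti-self-dual forms span a line. The kernel therefore has dimension three, and the fiber rotations fix only the multiples of $e$.

\subsubsection{Families along a Line}

Given a positive function $\zeta(x)$, we consider on $\R\times E$ the metric
\[
G_\zeta=dx^2+g_{\zeta(x)} .
\]
The quantities $r$, $A$ and $e$ are formed slice by slice. We also set
\begin{gather*}
W=-\zeta^2r^{-8}dx^2-\tfrac12(r^{-4}-2\zeta^2r^{-8})A,\\
H=r^{-2}\big(\tfrac14dx^2+\tfrac18A\big),\qquad J=\frac{r^2}{8\zeta}(g_\zeta-A),
\end{gather*}
and for a symmetric tensor $S$ we define the function
\[
(\Pi S)(x)=\frac1{\pi^2}\int_{\{x\}\times E}\langle S,e\rangle .
\]

\begin{lem}\label{lem-family}
We have $\Pi e=1$, $\Pi W=0$ and
\begin{equation}\label{eqn-ricG}
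\Ric(G_\zeta)=-\tfrac12\zeta''e+(\zeta')^2W .
\end{equation}
If $\zeta$ is constant, then $D\Ric_{G_\zeta}(H)=-W$ and $D\Ric_{G_\zeta}(J)=e$.
\end{lem}

\begin{proof}
The slices are Ricci-flat. Their second fundamental form $\mathrm{II}=\frac12\zeta'e$ is trace-free and divergence-free, and $\nabla_{\partial_x}A=0$. Hence $\Ric(G_\zeta)=-|\mathrm{II}|^2dx^2-\nabla_{\partial_x}\mathrm{II}$, which is \eqref{eqn-ricG}. The identity $\Pi W=0$ follows from $\int_{\sqrt\zeta}^\infty(r^{-8}-2\zeta^2r^{-12})r^3dr=0$.

Now let $\zeta$ be constant. A direct computation gives
\[
\Delta r^{-n}=n(n-2)r^{-n-2}-n(n+2)\zeta^2r^{-n-6},\qquad \nabla^2r^2=2g_\zeta-2\zeta e .
\]
The tensor $A$ is parallel in the radial direction, and $r^{-4}A$ is annihilated by $L$ and by $\dv$. For a function $\psi(r)$, it follows that
\[
2L(\psi A)=\big(-\Delta\psi+(8r^{-2}-24\zeta^2r^{-6})\psi\big)A,\qquad \dv(\psi A)=-r^{-4}d(r^4\psi).
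\]
These formulas give $LH=-W$ and $BH=0$. They also give
\[
D\Ric(r^2g_\zeta)=-6g_\zeta+2\zeta e,\qquad D\Ric(r^2A)=-6g_\zeta-6\zeta e,
\]
which proves the claim for $J$.
\end{proof}

\subsection{Surgery on the Equator}

\subsubsection{The Schwarzschild Metric}

Let $\gamma\subset\{0\}\times E$ be the equator of the zero section. It is an orbit of $K$, and has length $\pi$ for $G_1$. Let $\mathcal{G}$ be the group generated by $T^2$, the reflection $x\mapsto-x$, and the half-turn in $SU(2)/\Z_2$ which fixes a chosen point of $\gamma$. A tensor is called \emph{invariant} if it is preserved by $\mathcal{G}$.

The half-turn acts by $-1$ on the tangent space of $E$ at the chosen point, and it sends $K$ to $-K$. Thus $\nabla K=0$ along $\gamma$. In Fermi coordinates $(\theta,z)\in\R/\pi\Z\times\R^4$ about $\gamma$, with $z=(x,z')$, we therefore have $K=\frac12\partial_\theta$ and
\[
G_1=\gF+O(|z|^2),\qquad \gF=d\theta^2+dz^2 .
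\]
The group $\mathcal{G}$ acts by orthogonal maps in $z$ and by $\theta\mapsto\pm\theta+c$. It preserves no non-zero constant vector field. Fix $z_0<1/4$ such that the coordinates are valid for $|z|\leq2z_0$.

For a large integer $k$, we set
\[
m=\frac1{2k},\qquad \mu=m^2 .
\]
In the quotient by $\Z_k\subset\exp(\R K)$, the coordinate $\theta$ has period $2\pi m$. With this period, the Schwarzschild metric \cite{Tan63,Wit82}
\[
\gS=\Big(\frac{1-\psi}{1+\psi}\Big)^2d\theta^2+(1+\psi)^2dz^2,\qquad \psi=\frac{m^2}{4|z|^2},\qquad |z|\geq\frac m2,
\]
is a smooth, complete, Ricci-flat metric on $\Sigma=\R^2\times S^3$. The circles collapse along the sphere $|z|=m/2$. We have
\[
\gS=\gF+\mu\kappa+O(\mu^2|z|^{-4}),\qquad \kappa=|z|^{-2}\big(-d\theta^2+\tfrac12dz^2\big).
\]

\begin{defn}
The orbifold $Y_k$ is obtained from $\R\times E/\Z_k$ by deleting $\{|z|<m/2\}$ and collapsing the circles on $\{|z|=m/2\}$.
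\end{defn}

This is a surgery which replaces $S^1\times D^4$ by $D^2\times S^3$. The singular set of $Y_k$ consists of two lines of $\CC^2/\Z_k$ singularities, coming from the poles. Where $|z|\geq m$, we identify invariant tensors on $Y_k$ with their lifts to $\R\times E$. In particular, the orbifold lines play no role in the estimates.

\subsubsection{The Source Term}

The next lemma computes the effect of the surgery on $\zeta$. Its sign is essential for what follows. For $z\neq0$, set
\[
\mathcal{E}=D\Ric_{G_1}\big(\chi(|z|/z_0)\,\kappa\big),\qquad p=\Pi\mathcal{E},
\]
where $\Pi$ is formed with $\zeta\equiv1$.

\begin{lem}\label{lem-source}
We have $\mathcal{E}=O(|z|^{-2})$. The function $p$ is even, of class $C^{1/4}$, supported in $[-\frac12,\frac12]$, and $\int_\R p=3\pi$.
\end{lem}

\begin{proof}
For the flat metric, $B\kappa=0$ and $\nabla^*\nabla|z|^{-2}=4\pi^2\delta_\gamma$ in the sense of distributions. Since $G_1-\gF=O(|z|^2)$, we obtain $\mathcal{E}=O(|z|^{-2})$, with the corresponding bounds on derivatives. The H\"older continuity of $p$ follows, because $|z'|^{-9/4}$ is locally integrable on $\R^3$. As distributions,
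\[
D\Ric_{G_1}\big(\chi(|z|/z_0)\kappa\big)=\mathcal{E}+2\pi^2\big(-d\theta^2+\tfrac12dz^2\big)\delta_\gamma .
\]
The left side pairs to zero with $e$, since $Le=0$ and $\dv e=0$. Along $\gamma$ we have $e(\partial_\theta,\partial_\theta)=1$ and $\operatorname{tr}e=0$, so that $\langle-d\theta^2+\frac12dz^2,e\rangle=-\frac32$. As $\gamma$ has length $\pi$, this gives $\int\langle\mathcal{E},e\rangle=3\pi^3$.
\end{proof}

\subsection{Notation and Conventions}

Let $\jx=1+|x|$ and $\ell(x)=(1+\mu|x|)^{1/2}$. For a function $q(x)$, put
\[
\|q\|_\flat=\sup_x\ \jx^{5/4}\ell^{1/4}\Big(\sup_{I_x}|q|+\ell^{1/4}[q]_{1/4;I_x}\Big),\qquad I_x=[x-\ell/2,\,x+\ell/2].
\]

\begin{defn}
A function $\zeta\in C^{2,1/4}_{\rm loc}(\R)$ is \emph{admissible} if it is even, $\zeta(0)=1$, and $\|\zeta''-2\mu p\|_\flat\leq\mu$.
\end{defn}

We have $\int_0^\infty2p=3\pi$ and $\int_0^\infty\jx^{-5/4}=4$. An admissible function therefore has $5\mu\leq\zeta'\leq14\mu$ for $x\geq1$. In particular $v=\lim_{x\to+\infty}\zeta'$ exists, and
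\begin{equation}\label{eqn-zeta}
C^{-1}\ell^2\leq\zeta\leq C\ell^2,\qquad |\zeta'|+|\zeta''|\leq C\mu,\qquad \frac{|\zeta'|}{\zeta}\leq\frac C{\jx},\qquad \frac{|\zeta''|}{\zeta}\leq\frac{C}{\jx^2}.
\end{equation}
Set $\rho=(x^2+r^2)^{1/2}$. Then $r\geq C^{-1}\ell$ and $\mu\rho\leq Cr^2$. Our basic weight is
\[
\omega_0=\rho^{-5/4}r^{-1/4}.
\]
We define a length scale $d$ and a weight $\omega$ by
\[
(d,\omega)=(|z|,|z|^{-1/2})\ \text{ on }\{|z|\leq z_0\},\qquad (d,\omega)=(r,\omega_0)\ \text{ elsewhere}.
\]
On balls of radius $cd$, for a small constant $c>0$, the metrics we use have uniformly bounded geometry in $C^{2,1/4}$ after rescaling by $d^{-1}$. We let $\|h\|_2$ be the supremum of $\omega^{-1}$ times the rescaled $C^{2,1/4}$ norm of $h$ on these balls. We let $\|S\|_0$ be the supremum of $d^2\omega^{-1}$ times the rescaled $C^{1/4}$ norm of $S$.

These norms are used on $Y_k$, on $(\R\times E)\setminus\gamma$, and on $\Sigma$, where $(d,\omega)=(|z|,|z|^{-1/2})$ everywhere. On $\R\times E$ we also use the \emph{regular} norms, which are defined by taking $(d,\omega)=(r,\omega_0)$ everywhere. Different admissible functions give uniformly equivalent norms. Bounds of the form $O(\cdot)$ on tensors include the corresponding rescaled H\"older bounds.

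\begin{lem}\label{lem-norms}
For admissible $\zeta$ and invariant $S$, we have
\[
\|\Pi S\|_\flat\leq C\|S\|_0,\qquad \|qe\|_0+\|q\zeta W\|_0\leq C\|q\|_\flat .
\]
The second estimate also holds for the regular norms.
\end{lem}

\begin{proof}
The first estimate follows from $\int_{\sqrt\zeta}^\infty\omega_0r^{-2}\cdot\zeta r^{-4}\,r^3dr\leq C\jx^{-5/4}\ell^{-1/4}$ and, near $\gamma$, from the local integrability of $|z'|^{-5/2-1/4}$ on $\R^3$. For the second, both $e$ and $\zeta W$ are $O(\zeta r^{-4})$. Measuring the H\"older norm of $q$ at scale $r$ in place of $\ell$ costs a factor $(r/\ell)^{1/4}$. Since $\rho/\jx\leq Cr/\ell$, we have
\[
\jx^{-5/4}\ell^{7/4}(r/\ell)^{1/4}r^{-4}\leq C\omega_0r^{-2}.\qedhere
\]
\end{proof}

Until the end of Section \ref{sect-local}, the constants $C$ and the terms $o(1)$, taken as $k\to\infty$, are uniform over admissible $\zeta$.

\section{Ricci-Flat Metrics on the Local Model}\label{sect-local}

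The goal of this section is the following theorem. We first define the approximate metric which appears in it. For admissible $\zeta$, let
\begin{equation}\label{eqn-approx}
\hat g_\zeta=\begin{cases}
\gS+\big(1-\chi(|z|/m)\big)(G_\zeta-\gF) & \text{on }\{|z|\leq z_0\},\\[2pt]
G_\zeta+\chi(|z|/z_0)(\gS-\gF)+v^2\chi(2r/|x|)\,H & \text{elsewhere.}
\end{cases}
\end{equation}
The last term is supported in $\{r\leq|x|\}$, away from the surgery. This defines an invariant metric on $Y_k$.

\begin{thm}\label{thm-local}
For all sufficiently large $k$, there are an admissible function $\zeta$ and an invariant tensor $h$ on $Y_k$ with $\|h\|_2\leq C\mu$, such that $\hat g_\zeta+h$ is a complete Ricci-flat metric.
\end{thm}

The metric is $C^{2,1/4}$ in our charts, and hence analytic in harmonic coordinates \cite{DK81}. Away from the axis it is asymptotic to the flat cone $\R\times\CC^2/\Z_{2k}$. It is not a product, since it is not flat and its curvature tends to zero at infinity.

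\subsection{The Approximate Solution}

We split a tensor on $Y_k$ as $S=S_\inn+S_\out$, where $S_\inn=\chi(|z|/m^{1/2})S$. The first piece can be regarded as a tensor on $\Sigma$, and the second as a tensor on $\R\times E$.

\begin{lem}\label{lem-error}
There is a constant $C_1$ such that, for admissible $\zeta$,
\[
\|\Ric(\hat g_\zeta)\|_0\leq C_1\mu,\qquad \big\|\Pi\big(\Ric(\hat g_\zeta)_\out\big)+\tfrac12\zeta''-\mu p\big\|_\flat=o(\mu).
\]
\end{lem}

\begin{proof}
On $\{|z|\leq2z_0\}$ we have $G_\zeta-\gF=O(|z|^2)$ and $\gS-\gF=O(\mu|z|^{-2})$. Since $\gS$ is Ricci-flat and $\Ric(G_\zeta)=O(\mu)$, the main error consists of the cross terms between these two tensors. Thus $\Ric(\hat g_\zeta)=O(\mu|z|^{-2})$ on this set, and $\|\Ric(\hat g_\zeta)_\inn\|_0=o(\mu)$.

On the support of the outer piece, we claim that
\begin{equation}\label{eqn-expansion}
\Ric(\hat g_\zeta)=-\tfrac12\zeta''e+\mu\mathcal{E}+\big((\zeta')^2-v^2\big)W+\mathcal{T},\qquad \|\mathcal{T}\|_0=o(\mu).
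\end{equation}
By \eqref{eqn-ricG}, there are two contributions to $\mathcal{T}$ to consider.

$\bullet$ The higher order terms in $\gS-\gF$ are $O(\mu^2|z|^{-6})$. On $\{|z|\geq m^{1/2}\}$ they have norm $O(\mu^2m^{-7/4})=o(\mu)$.

$\bullet$ The remaining terms are $v^2\big(W+D\Ric_{G_\zeta}(\chi(2r/|x|)H)\big)$ and a quadratic term of size $O(\mu^4r^{-6})$. Where $2r\leq|x|$, Lemma \ref{lem-family} cancels all linear terms which contain no derivative of $\zeta$, and by \eqref{eqn-zeta} the others are $O(\mu^2r^{-3}|x|^{-1})$. Where $2r\geq|x|$, every term is $O(\mu^2r^{-4})$. Using $\mu\rho\leq Cr^2$, the total is $O(\mu^2r^{-3}\rho^{-1})$, and its norm is at most
\[
C\mu^2\sup\rho^{1/4}r^{-3/4}\leq C\mu^{7/4}.
\]
This proves \eqref{eqn-expansion}. Next, integrating $\zeta''$ from infinity and using $\mu\jx\leq C\ell^2$ gives
\[
\big\|\big((\zeta')^2-v^2\big)/\zeta\big\|_\flat\leq C\mu .
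\]
Lemma \ref{lem-norms} now yields the first estimate. For the second, apply $\Pi$ to the outer piece of \eqref{eqn-expansion}. The inner pieces of $e$, $\mathcal{E}$ and $W$ have norm $o(1)$, and we have $\Pi e=1$, $\Pi W=0$ and $\|\Pi\mathcal{E}-p\|_\flat=o(1)$.
\end{proof}

\subsection{The Main Lemma}

We now invert the linearized operator on $\R\times E$, up to multiples of $e$. In this subsection $L=L_{G_\zeta}$.

\begin{lem}\label{lem-main}
Let $k$ be large and let $\zeta$ be admissible. For each invariant $S$ on $(\R\times E)\setminus\gamma$ with $\|S\|_0<\infty$, there are a unique invariant tensor $h$ and a unique function $q(x)$, both of finite norm, such that
\begin{equation}\label{eqn-outer}
Lh=S-qe,\qquad \Pi h=0 .
\end{equation}
They satisfy $\|h\|_2\leq C\|S\|_0$ and $\|q-\Pi S\|_\flat\leq C\mu\|S\|_0$.
\end{lem}

\begin{proof}
$\bullet$ Step 1. We show that $L$ almost preserves the condition $\Pi h=0$. Write
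\[
L=-\tfrac12\nabla_{\partial_x}^2+L^E+L',
\]
where $L^E$ is the operator of the product metric with $\zeta$ frozen at the given slice. The operator $L'$ is of first order. Its coefficients are built from $\mathrm{II}$ and its first derivatives, and they are $O(\mu r^{-2})$.

Integration by parts gives $\Pi L^Eh=0$. If $\Pi h=0$, then differentiating this identity twice gives
\[
\int_E\langle\nabla_{\partial_x}^2h,e\rangle=-\int_E\big(2\langle\nabla_{\partial_x}h,\nabla_{\partial_x}e\rangle+\langle h,\nabla_{\partial_x}^2e\rangle\big).
\]
By \eqref{eqn-zeta}, both derivatives of $e$ are $O(\mu r^{-4})$. Hence $\Pi Lh$ is an integral of $h$ and $\nabla h$ alone, and
\begin{equation}\label{eqn-PiL}
|\Pi Lh|(x)\leq C\mu\int_{\{x\}\times E}(|h|+|\nabla h|)\,r^{-4}.
\end{equation}
We note that $\int_E\omega_0r^{-4}\leq C\jx^{-5/4}\ell^{-1/4}$. The same formula bounds the H\"older norm of $\Pi Lh$ in terms of the $C^{1,1/4}$ norms of $h$ at scale $\ell$, so that $\|\Pi Lh\|_\flat\leq C\mu\|h\|_2$. Any solution of \eqref{eqn-outer} has $q=\Pi S-\Pi Lh$. The estimate for $q$ will therefore follow from the estimate for $h$.

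$\bullet$ Step 2. Let $2\leq T\leq\infty$, and let $h$ be an invariant tensor on $[-T,T]\times E$ which vanishes on the boundary and satisfies $\Pi h=0$. Put
\[
[h]=\sup\omega_0^{-1}(|h|+\ell|\nabla h|).
\]
We claim that if $[h]<\infty$, then
\begin{equation}\label{eqn-apriori}
[h]\leq C\sup r^2\omega_0^{-1}|Lh|,
\end{equation}
with $C$ independent of $T$.

On the flat cone, the function $u=(x^2+s^2)^{-5/8}s^{-1/4}$ satisfies
\[
\Delta u=-\Big(\frac7{16s^2}+\frac{25}{16(x^2+s^2)}\Big)u .
\]
Let $R$ be a large constant. On $\{s\geq R\ell\}$, the metric $G_\zeta$ is close to the flat one, so $u$ is comparable to $\omega_0$ and $\Delta u\leq-C^{-1}r^{-2}u$. On this set we also have $|\Rm|\leq C(R^{-4}+\mu)r^{-2}$ and $\Delta|h|\geq-2|Lh|-C|\Rm||h|$. We apply the maximum principle there, and then the gradient estimate on balls of radius $c\ell$. For $R$ and $k$ large, the curvature term can be absorbed, and we obtain
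\[
[h]\leq C\sup r^2\omega_0^{-1}|Lh|+C\sup_{s\leq R\ell}\omega_0^{-1}|h| .
\]

Suppose that \eqref{eqn-apriori} fails. Then there are $k_i\to\infty$, admissible functions $\zeta_i$, and tensors $h_i$ with $[h_i]=1$ and $\sup r^2\omega_0^{-1}|Lh_i|\to0$. There are also points $(x_i,y_i)\in\{s\leq R\ell\}$ at which $|h_i|\geq C^{-1}\omega_0$. Translate by $x_i$, rescale lengths by $\zeta_i(x_i)^{-1/2}$, and normalize $h_i$ by $\omega_0(x_i,y_i)$. By \eqref{eqn-zeta}, the metrics subconverge to $G_1$ on $I\times E$, for a closed interval $I$ of positive length.

Along a subsequence, either $x_i$ is bounded or $|x_i|/\ell(x_i)\to\infty$. In both cases, the tensors subconverge in $C^1_{\rm loc}$ to a $T^2$-invariant tensor $h_\infty\neq0$ with
\[
L_{G_1}h_\infty=0,\qquad |h_\infty|\leq Cr^{-1/4},\qquad \Pi h_\infty=0 .
\]
The last identity holds by dominated convergence. If $I\neq\R$, then $h_\infty$ vanishes on the boundary, and we extend it to $\R\times E$ by odd reflection.

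We now use \cite[Lemma A.1]{Wal13}. It states that if $\mathcal{D}$ is a non-negative, formally self-adjoint, uniformly elliptic operator of second order, over a manifold of bounded geometry and subexponential volume growth, then every bounded solution of $(-\partial_x^2+\mathcal{D})h=0$ is independent of $x$. This applies by \ref{EH1}. The components of $h_\infty$ involving $dx$ are then a decaying harmonic function and a decaying harmonic $1$-form on $E$, so they vanish. By \ref{EH2}, $h_\infty$ is a multiple of $e$. Since $\Pi h_\infty=0$, it is zero. This contradiction proves \eqref{eqn-apriori}.

$\bullet$ Step 3. We prove the lemma for the regular norms. Fix $T<\infty$, and consider the Hilbert space of invariant $h\in H^1_0([-T,T]\times E)$ with $\Pi h=0$. On this space, the quadratic form of $L$ is the sum of a coercive form and a compact one. Indeed, the Poincar\'e inequality holds in $x$, and the curvature tends to zero at infinity. The weak problem is therefore Fredholm of index zero. Note that $S$ is square integrable on the slab.

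A weak solution satisfies \eqref{eqn-outer} with $q=\Pi S-\Pi Lh$, which lies in $L^2$ by Step 1. Hence $h\in H^2$, so $q$ is bounded, and $h$ tends to zero at infinity. Comparison with $u$ then shows that $[h]<\infty$. From \eqref{eqn-PiL}, \eqref{eqn-apriori} and Lemma \ref{lem-norms}, we get
\[
[h]\leq C\|S\|_0+C\mu[h].
\]
For large $k$, this gives uniqueness, hence existence, and the bound $[h]\leq C\|S\|_0$. The same argument gives uniqueness for $T=\infty$.

Letting $T\to\infty$, we obtain a solution on $\R\times E$. Interior $C^{1,1/4}$ estimates at scale $\ell$ and Step 1 give $\|q\|_\flat\leq C\|S\|_0$. The Schauder estimates at scale $r$ then give $\|h\|_2\leq C\|S\|_0$.

$\bullet$ Step 4. Finally, we allow $S$ to be singular along $\gamma$. On a fixed small tube $\{0<|z|<\sigma\}$, we have $\Delta|z|^{-1/2}\leq-\frac12|z|^{-5/2}$, and the curvature is bounded. Solving Dirichlet problems on shells with this barrier gives an invariant solution of $Lh_0=S$ on the tube, with $\|h_0\|_2\leq C\|S\|_0$. Set
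\[
h_1=\chi(4|z|/\sigma)h_0-fe,\qquad f=\Pi\big(\chi(4|z|/\sigma)h_0\big).
\]
The function $f$ has compact support, and it is bounded in $C^{2,1/4}$ as in Lemma \ref{lem-norms}. Then $\Pi h_1=0$, and the regular norm of $S-Lh_1$ is at most $C\|S\|_0$. Applying Step 3 to this tensor gives the required solution.

If $S=0$, then $q$ is H\"older continuous and $h=O(|z|^{-1/2})$. The singularity along $\gamma$ is then removable, and uniqueness follows from Step 3.
\end{proof}

\subsection{Applying the Main Lemma}

\subsubsection{An Approximate Inverse}

By Proposition \ref{propn-schw} in the appendix, $L_{\gS}$ is invertible on invariant tensors on $\Sigma$, and $\|L_{\gS}^{-1}S\|_2\leq C\|S\|_0$. We combine this with the main lemma.

Choose cutoff functions $\beta_\inn$ and $\beta_\out$ which are fixed smooth functions of $\log|z|/\log m$, as follows. We take $\beta_\inn=1$ for $|z|\leq m^{2/5}$ and $\beta_\inn=0$ for $|z|\geq m^{1/5}$. We take $\beta_\out=0$ for $|z|\leq m^{4/5}$ and $\beta_\out=1$ outside $\{|z|\leq m^{3/5}\}$.

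Given an invariant $S$ on $Y_k$, let $(h_\out,q_\zeta(S))$ be the solution of \eqref{eqn-outer} with source $S_\out$, and set
\[
\mathcal{P}_\zeta S=\beta_\inn L_{\gS}^{-1}S_\inn+\beta_\out h_\out .
\]
Then $\|\mathcal{P}_\zeta S\|_2\leq C\|S\|_0$. At scale $d$, the derivatives of the cutoffs are $O(|\log m|^{-1})$. We also have $\hat g_\zeta-\gS=o(1)$ on the support of $\beta_\inn$, and $\hat g_\zeta-G_\zeta=o(1)$ on the support of $\beta_\out$. Therefore
\begin{equation}\label{eqn-param}
L_{\hat g_\zeta}\mathcal{P}_\zeta S=S-q_\zeta(S)\,\beta_\out e+\mathcal{R}_\zeta S,\qquad \|\mathcal{R}_\zeta S\|_0\leq o(1)\|S\|_0 .
\end{equation}

\subsubsection{The Nonlinear Equation}

\begin{proof}[Proof of Theorem \ref{thm-local}]
For $g=\hat g_\zeta+h$, let $V^a=g^{bc}(\Gamma^a_{bc}-\hat\Gamma^a_{bc})$ be the DeTurck vector field. Then
\begin{equation}\label{eqn-deturck}
\Ric(g)-\tfrac12\mathcal{L}_Vg=\Ric(\hat g_\zeta)+L_{\hat g_\zeta}h+Q_\zeta(h).
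\end{equation}
The term $Q_\zeta$ is built from $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$. Since $\omega\leq Cm^{-1/2}$ on $Y_k$, we have $\|Q_\zeta(h)\|_0\leq Cm^{-1/2}\|h\|_2^2$ whenever $\|h\|_2\leq C\mu$.

We may take $C_1$ large enough that Lemma \ref{lem-error} holds with the norm defined by one fixed admissible function. Let $\mathcal{K}$ be the set of pairs $(\zeta,S)$, where $\zeta$ is admissible and $S$ is invariant with $\|S\|_0\leq2C_1\mu$ in this norm. The set $\mathcal{K}$ is convex, and it is compact in $C^2_{\rm loc}\times C^0_{\rm loc}$. We define a map $(\zeta,S)\mapsto(\tilde\zeta,\tilde S)$ by
\begin{align*}
\tilde S&=-\Ric(\hat g_\zeta)-\mathcal{R}_\zeta S-Q_\zeta(\mathcal{P}_\zeta S),\\
\tilde\zeta''&=\zeta''-2q_\zeta(\tilde S),\qquad \tilde\zeta(0)=1,\quad\tilde\zeta'(0)=0 .
\end{align*}
We have $\|\tilde S+\Ric(\hat g_\zeta)\|_0=o(\mu)$, so $\|\tilde S\|_0\leq2C_1\mu$ for large $k$. Lemmas \ref{lem-error} and \ref{lem-main} give
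\[
\big\|q_\zeta(\tilde S)-\tfrac12\zeta''+\mu p\big\|_\flat=o(\mu).
\]
Thus $\|\tilde\zeta''-2\mu p\|_\flat=o(\mu)$, and the map sends $\mathcal{K}$ to itself.

The map is also continuous. Suppose $(\zeta_i,S_i)\to(\zeta,S)$ in $\mathcal{K}$. The limiting slopes $v_i$ converge by dominated convergence. The solutions of the inner and outer linear problems are bounded in the weighted norms, so they subconverge in $C^2_{\rm loc}$. Dominated convergence allows us to pass to the limit in $\Pi$, and uniqueness identifies the limits.

By the Schauder--Tychonoff theorem there is a fixed point $(\zeta,S)$, and it satisfies $q_\zeta(S)=0$. For $h=\mathcal{P}_\zeta S$, equation \eqref{eqn-param} shows that the right side of \eqref{eqn-deturck} vanishes.

It remains to show that $V=0$, for which we use a standard argument \cite{FLW11}. The Bianchi identity applied to $\Ric(g)=\frac12\mathcal{L}_Vg$ gives $\nabla^*\nabla V=\Ric(V)$, and so
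\[
\Delta|V|^2+V(|V|^2)=2|\nabla V|^2\geq0 .
\]
This holds in the weak sense, and $V\in C^{1,1/4}$. Since $V$ tends to zero at infinity, the maximum principle gives $V=0$. Hence $g$ is Ricci-flat. It is complete because it is uniformly equivalent to $\hat g_\zeta$.
\end{proof}

\section{Metrics on Closed Manifolds}\label{sect-global}

We now fix $k$, together with $\zeta$, $v$ and $h$ as in Theorem \ref{thm-local}. From here on, constants may depend on these choices, and only pointwise bounds on two derivatives are needed. We write $G_0$ for the flat metric on $\R\times\CC^2/\Z_{2k}$.

\subsection{Truncating the Local Model}

Cutting off the local model directly at distance $P$ produces Ricci curvature of order $P^{-2}$. This is not enough, as we want to shrink the resulting block by an arbitrary further factor. We use the tensor $J$ and a logarithmic cutoff to move the error into the Weyl curvature. The link between the ambient curvature and the Eguchi--Hanson obstruction which underlies this step is due to Biquard \cite{Biq13}.

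\begin{propn}\label{propn-block}
For every $\epsilon>0$, there are $P>1$ and a $T^2$-invariant $C^2$ metric on $\{|x|\leq4P\}\subset Y_k$ with the following properties.
\begin{enumerate}[label=\roman*)]
\item $|\Ric|\leq\epsilon P^{-2}$.
\item The metric equals $G_0$ for $s\geq2P$. For $|x|\geq3P$, it is the product of $dx^2$ with a metric on $E/\Z_k$, which is the same at both ends.
\item Every point lies within distance $CP$ of $\{s\geq2P\}$, where $C$ is independent of $\epsilon$.
\end{enumerate}
\end{propn}

\begin{proof}
As $|x|\to\infty$, the function $\ell^2$ is comparable to $|x|$. Admissibility therefore gives
\begin{equation}\label{eqn-asymp}
\zeta''=O(|x|^{-11/8}),\qquad |\zeta'|=v+O(|x|^{-3/8}),\qquad \zeta=v|x|+O(|x|^{5/8}).
\end{equation}
Choose an even function $Z(t)$ which is smooth and positive for $t\neq0$, equals $v|t|$ for $|t|\leq2$, and is constant for $|t|\geq3$. Set
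\[
\zeta_P=\chi(|x|/P)\,\zeta+\big(1-\chi(|x|/P)\big)PZ(x/P).
\]
In what follows, $r$, $\rho$, $e$, $W$, $H$ and $J$ are formed with $\zeta_P$. Let $\hat g_P$ be given by \eqref{eqn-approx}, with $\zeta_P$ in place of $\zeta$ and $Z'(x/P)^2$ in place of $v^2$. Let $\chi_P=\chi(6\log r/\log P-3)$, which equals $1$ for $r\leq P^{2/3}$ and $0$ for $r\geq P^{5/6}$. Define
\[
g_P=\hat g_P+\frac{Z''(x/P)}{2P}\,\chi_PJ+\chi(\rho/P)\,h,
\]
where the middle term is supported in $\{2P\leq|x|\leq3P\}$. We claim that $\Ric(g_P)=o(P^{-2})$ as $P\to\infty$.

$\bullet$ On $\{\rho\leq P\}$, the metric $g_P$ is the Ricci-flat metric of Theorem \ref{thm-local}.

$\bullet$ On $\{\rho\geq P\}$, we have $r\geq C^{-1}P^{1/2}$ for $|x|\leq4P$. The term containing $h$ contributes $O(\omega_0r^{-2})=O(P^{-19/8})$. Where also $|x|\leq P$, Lemma \ref{lem-error} gives the same bound for $\Ric(\hat g_P)$.

$\bullet$ On $\{P\leq|x|\leq4P\}$, the function $\zeta_P$ is comparable to $P$, and each derivative in $x$ gains a factor $P^{-1}$. Lemma \ref{lem-family} gives, with $Z'$ and $Z''$ evaluated at $x/P$,
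\[
\Ric(g_P)=-\tfrac12\big(\zeta_P''-P^{-1}Z''\big)e+\big((\zeta_P')^2-(Z')^2\big)W+\text{remainder}.
\]
Here $|e|\leq CP^{-1}$ and $|W|\leq CP^{-2}$. By \eqref{eqn-asymp}, the two displayed terms are $O(P^{-19/8})$.

We turn to the remainder. As in Lemma \ref{lem-error}, the part coming from $H$ is $O(r^{-3}P^{-1})=O(P^{-5/2})$. The tensor $P^{-1}Z''J$ is $O(r^2P^{-2})$, so the derivatives of $\chi_P$ contribute $O(P^{-2}/\log P)$. Its derivatives in $x$ and its quadratic terms contribute $O(P^{-2-1/6})$. Finally, the uncancelled term $(1-\chi_P)P^{-1}Z''e$ is $O(r^{-4})$ on $\{r\geq P^{2/3}\}$, hence $O(P^{-8/3})$. This proves the claim.

On $\{P\leq s\leq2P\}$, the difference $g_P-G_0$ tends to zero in $C^2$ at scale $P$. The metric
\[
G_0+\chi(s/P)(g_P-G_0)
\]
therefore satisfies i) for large $P$. It satisfies ii) because $Z$ is even, and constant for $|t|\geq3$. Away from a fixed neighborhood of the surgery, it is uniformly equivalent to $G_{\zeta_P}$. Following the radial lines in $s$ gives iii).
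\end{proof}

\subsection{Resolving the Orbifold Circles}

The remaining singularities can be removed at a much smaller scale, at almost no cost.

\begin{lem}\label{lem-resolve}
Let $g$ be a smooth metric on a closed five-dimensional orbifold, and let $\Gamma$ be a circle of $\CC^2/\Z_k$ singularities, where $\Z_k\subset SU(2)$. Suppose that near $\Gamma$, the metric is invariant under a torus which fixes $\Gamma$ and acts on $\CC^2$ as the diagonal torus. Then for every $\epsilon>0$, the fiberwise minimal resolution along $\Gamma$ carries a metric which equals $g$ outside the $\epsilon$-neighborhood of $\Gamma$, and for which $\sup|\Ric|$ and the diameter exceed those of $g$ by at most $\epsilon$.
\end{lem}

\begin{proof}
The circle $\Gamma$ is a geodesic. Its normal holonomy commutes with the diagonal torus, and so lies in that torus. In Fermi coordinates $(t,y)$ we have $g=g_0+O(|y|^2)$, where $g_0=dt^2+dy^2$ is the flat metric on the mapping torus of the holonomy. For a cutoff function $\beta(|y|)$,
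\[
\Ric\big(g_0+\beta(g-g_0)\big)=\beta\,\Ric(g)+O\big(|y||\beta'|+|y|^2|\beta''|+|y|^2\big).
\]
Choose a logarithmic cutoff which vanishes near $\Gamma$ and equals $1$ outside a thin tube. The error is then as small as we like. We may therefore assume that $g=g_0$ on $\{|y|\leq2\delta\}$ for some $\delta>0$.

The minimal resolution of $\CC^2/\Z_k$ carries a Ricci-flat ALE metric which is invariant under the diagonal torus, namely a Gibbons--Hawking metric with collinear centers \cite{GH78}. Scale it by a factor $\lambda$, form the mapping torus, and interpolate with $g_0$ on $\{\delta\leq|y|\leq2\delta\}$. As $\lambda\to0$ with $\delta$ fixed, the Ricci curvature of the interpolation tends to zero. The diameter bound holds because curves can be pushed off a thin tube around $\Gamma$ with a small increase in length, and each point of the new region is close to the boundary of that tube.
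\end{proof}

\subsection{Placing the Blocks}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $O=S^5/\Z_{2k}$, where $\Z_{2k}\subset SU(2)$ acts on the first two coordinates of $\CC^3$. Its singular set is one circle. Fix an orbifold metric on $O$ for which a neighborhood of this circle is
\[
\big((\R/8\Z)\times\{s<3\},\,G_0\big).
\]

Given $j\geq1$, apply Proposition \ref{propn-block} with $\epsilon=j^{-3}$, and multiply all lengths by $(jP)^{-1}$. The resulting block has length $8/j$, equals the flat cone for $s\geq2/j$, and has $|\Ric|\leq1/j$. By property ii), we can join $j$ copies of it in a cycle, and use them to replace the tube $\{s\leq2/j\}$ in $O$.

This gives a closed orbifold with a $C^2$ metric, whose singular set consists of two circles of $\CC^2/\Z_k$ singularities. We approximate the metric in $C^2$ by a smooth one which is $T^2$-invariant in the tube. We then apply Lemma \ref{lem-resolve} to both circles, and call the result $(M_j,g_j)$.

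The set $O\setminus\{s\leq2\}$ is unchanged, so the volume is bounded below independently of $j$. The Ricci curvature is bounded in terms of that of $O$. By property iii), the diameter is bounded independently of $j$. After multiplying all the metrics by one fixed constant, we have $|\Ric(g_j)|\leq4$.

It remains to identify the topology. Resolving the two singular points of $E/\Z_k$ gives the minimal resolution $X$ of $\CC^2/\Z_{2k}$, which is simply connected. Without the surgeries, our construction would therefore produce
\[
M_0=(S^1\times X)\cup(D^2\times S^3/\Z_{2k}).
\]
This manifold is simply connected by van Kampen's theorem, since each piece kills the fundamental group of the other. The manifold $M_j$ is obtained from $M_0$ by surgery on $j$ disjoint circles. Surgery on a circle in a simply connected five-manifold is a connected sum with an $S^3$-bundle over $S^2$. Hence $M_j$ is simply connected, and $b_2(M_j)=b_2(M_0)+j$.
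\end{proof}

\appendix

\section{The Linearized Operator on the Schwarzschild Metric}

The absence of static perturbations of the Schwarzschild metric is known from a mode analysis by Ishibashi--Kodama \cite{IK03}. Here we give a direct proof of the statement used above. It linearizes the conformal method and the divergence identity from the black hole uniqueness theorems \cite{BM87,GIS02,Rob77}.

\begin{propn}\label{propn-schw}
For every invariant $S$ on $\Sigma$ with $\|S\|_0<\infty$, there is a unique invariant $h$ with $\|h\|_2<\infty$ and $L_{\gS}h=S$. It satisfies $\|h\|_2\leq C\|S\|_0$, with $C$ independent of $m$.
\end{propn}

By scaling, we may take $m=2$. With $R=|z|+|z|^{-1}$, we then have
\[
\gS=N^2d\theta^2+N^{-2}dR^2+R^2g_{S^3},\qquad N^2=1-4R^{-2}.
\]
For $0<\nu<2$, we compute
\begin{equation}\label{eqn-barrier}
\Delta R^{-\nu}=-\nu(2-\nu)R^{-\nu-2}-4\nu^2R^{-\nu-4}.
\end{equation}
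Taking $\nu=1/2$, the maximum principle shows that $\nabla^*\nabla$ is an isomorphism between our weighted spaces. The curvature is $O(R^{-4})$, so $L_{\gS}$ is Fredholm of index zero. It suffices to prove that it is injective.

Let $h$ be an invariant tensor in the kernel. By \eqref{eqn-barrier} with $\nu=3/2$, we have $h=O(R^{-3/2})$. The $1$-form $Bh$ is harmonic and decays, so $Bh=0$, and hence $D\Ric(h)=0$. The main step is the following.

\begin{lem}\label{lem-gauge}
On $\{|z|>1\}$, we have $h=\mathcal{L}_V\gS$ for a vector field $V$ which is independent of $\theta$.
\end{lem}

\begin{proof}
The parts of $h$ which are odd and even under $\theta\mapsto-\theta$ solve the same equations, and we treat them separately. Write $\gS=N^2d\theta^2+\bar g$.

$\bullet$ The odd part has the form $N^2(d\theta\otimes a+a\otimes d\theta)$, for a $1$-form $a$ which is smooth on $\Sigma$. The mixed components of $D\Ric=0$ give $d^*(N^3da)=0$ with respect to $\bar g$. We integrate this against $a$. The boundary terms vanish, since $N=0$ on $\{|z|=1\}$ and $|a||da|=O(R^{-4})$ at infinity. Hence $da=0$, so $a=d\phi$, and the odd part is $\mathcal{L}_{\phi\partial_\theta}\gS$.

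$\bullet$ The even part is a variation of $(N,\bar g)$ which solves the linearization of the static equations $\Delta N=0$ and $N\Ric(\bar g)=\nabla^2N$. Introduce
\[
\tilde g=\Big(\frac{1+N}2\Big)^2\bar g,\qquad w=\frac{1+N}{1-N},\qquad \lambda=\frac{|dw|_{\tilde g}^2}{2w}=\frac{8|dN|^2_{\bar g}}{(1-N^2)^3}.
\]
For the Schwarzschild metric, $\tilde g=dz^2$, $w=|z|^2$ and $\lambda=2$. In terms of $\tilde g$, and with $T=\Ric(\tilde g)$, the static equations become
\begin{equation}\label{eqn-static}
\operatorname{tr}T=0,\qquad \nabla^2w-\lambda\tilde g=\tfrac12w(w^2-1)T .
\end{equation}
Differentiating the definition of $\lambda$ then gives
\[
d\lambda=\tfrac12(w^2-1)\,T(\nabla w).
\]
We denote variations by a dot. The tensor $\dot T$ is trace-free and divergence-free on the flat background, so
\[
\dv\Big(\frac{d\dot\lambda}{w^2-1}\Big)=0\qquad\text{on }\{|z|>1\}.
\]
Smoothness of the five-dimensional metric fixes the value of $|dN|$ on $\{|z|=1\}$, so $\dot\lambda=0$ there. The decay of $h$ gives $\dot\lambda=o(w)$ at infinity. The positive function $w+w^{-1}$ solves the same equation, and the maximum principle gives $\dot\lambda=0$. It follows that $\dot T(\nabla w)=0$. Thus $\dot T$ is tangent to the spheres $\{|z|=\mathrm{const}\}$, and it is trace-free and divergence-free on each of them.

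Such tensors on $S^3$ lie in the representations of $SU(2)\times SU(2)$ with spins $(j_1,j_2)$ satisfying $|j_1-j_2|=2$. These representations do not occur in functions or $1$-forms on $S^3$. A component $h'$ of $h$ of such a type is therefore tangent to the spheres and trace-free. The sectional curvature of $\gS$ along the spheres is $4R^{-4}$, so $\langle\mathring{R}h',h'\rangle=-4R^{-4}|h'|^2$. Hence $|h'|^2$ is subharmonic and decays, and $h'=0$. Since $\dot T$ depends equivariantly on $h$, we conclude that $\dot T=0$.

By \eqref{eqn-static}, the variation of $\nabla^2w-\lambda\tilde g$ now vanishes. Differentiating and commuting derivatives shows that the linearized curvature of $\tilde g$ annihilates $\nabla w$. It is then an algebraic curvature tensor in dimension three with zero Ricci contraction, so it vanishes. As $\{|z|>1\}\subset\R^4$ is simply connected, the variation of $\tilde g$ equals $\mathcal{L}_V\tilde g$ for some vector field $V$.

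The function $\dot w-V(w)$ has zero Hessian, and $\dot\lambda=0$ forces it to be linear in $z$. After adding a constant vector field to $V$, it vanishes. The even part of $h$ is then $\mathcal{L}_V\gS$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propn-schw}]
Let $V$ be as in Lemma \ref{lem-gauge}. Differentiating $h=\mathcal{L}_V\gS$ gives the usual identity
\[
\nabla^2V=\Rm*V+\nabla h .
\]
Integrating along radial geodesics shows that $V$ is bounded near the sphere $\{|z|=1\}$. We have $\nabla^*\nabla V=-Bh=0$, and this sphere has codimension two, so $V$ extends smoothly to $\Sigma$.

Near infinity, the same identity gives
\[
|\partial^2V|\leq C\big(R^{-4}|V|+R^{-3}|\partial V|+R^{-5/2}\big)
\]
in the flat coordinates. Hence $V$ is the sum of an affine function of $z$ and a term of size $O(R^{-1/2})$. Since $h$ decays, the linear part is a rotation of $\R^4$. This is a Killing field of $\gS$, and we subtract it. Averaging over $\mathcal{G}$ does not change $h$, and it removes the constant part.

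Now $V$ is harmonic and tends to zero at infinity. Therefore $V=0$ and $h=0$.
\end{proof}

\end{document}
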